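\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[square,authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\pt}{\partial_\theta}

\begin{document}

\title{Two-fluid plasma equilibria without symmetry and Grad's existence problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that nondegenerate axisymmetric equilibria of the compressible Euler-Maxwell equations with toroidal flow persist under non-axisymmetric deformations of the wall and of the applied magnetic field, provided an explicit ellipticity condition holds and the toroidal field avoids a discrete set of values. The deformed equilibria are smooth. Their frozen-in fields keep their nested invariant tori and their shear, and nothing singular happens on the rational tori. In particular, every perfectly conducting wall close to a torus of revolution encloses a smooth two-fluid equilibrium with nonconstant Bernoulli functions.
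\end{abstract}

\section{Introduction}

A steady \textit{two-fluid plasma} in a domain $\mathcal D\subset\mathbb R^3$ is governed by the Euler-Maxwell system
\begin{equation}\label{EM}
\left\{
\begin{array}{l}
\displaystyle m_s\nabla_{u_s}u_s+\frac1{n_s}\operatorname{grad}p_s(n_s)=q_s(-\operatorname{grad}\phi+u_s\times B),\qquad \Div(n_su_s)=0,\\[3mm]
\displaystyle \operatorname{curl}B=\sum_sq_sn_su_s,\qquad \Div B=0,\qquad-\Delta\phi=\sum_sq_sn_s.
\end{array}\right.
\end{equation}
The species $s$ has mass $m_s>0$, charge $q_s\neq0$, density $n_s>0$, velocity $u_s$, and a smooth pressure law with $p_s'>0$. One usually takes ions and electrons, but any finite number of species is allowed below.

Magnetic confinement relies on equilibria whose frozen-in field is tangent to nested tori. They are plentiful under axial symmetry. \cite{Gr} asked whether there is a general class of smooth toroidal equilibria without symmetry, and argued that in ideal magnetohydrodynamics (MHD) there is not. If the rotational transform varies from torus to torus, that is, if there is \textit{shear}, then the rational tori are dense. On each of them a deformation of the wall is expected to create a singular current or to flatten the pressure.

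Three ways of dealing with this obstruction are known. One can admit pressure jumps and current sheets, as in \cite{BrLa} and \cite{EnLuPe}. One can modify the equilibrium equation, as in \cite{Ruth} and \cite{Burby}. Finally, one can look for exceptional solutions. Examples with a mirror symmetry were found in \cite{Lo} and \cite{DrElGi}. Counterexamples to Grad's conjecture were recently given in \cite{GoLiTa} and \cite{La}, the latter including explicit ones with shear; see also \cite{EnPePe}, \cite{LaSa} and, for MHD with flow, \cite{Ka26}. In these counterexamples the wall is produced by the construction and is not prescribed. Steady Euler flows between non-flat walls are studied in the preprint arXiv:2612.39691.

For the system \eqref{EM}, from which MHD is derived, and for its quasineutral versions, equilibrium theory has been developed under axial or helical symmetry; see \cite{St}, \cite{Go}, \cite{GuBe}, and \cite{Ka18}. To our knowledge Grad's problem has been open for \eqref{EM}. Nor do we know of a result, for \eqref{EM} or for ideal MHD, by which a smooth sheared toroidal equilibrium survives all small deformations of its wall.

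In this paper we prove such a result for \eqref{EM}. Theorem \ref{main} gives an explicit inequality, involving an integer $N\ge1$, under which an axisymmetric equilibrium persists for all small deformations with $N$ field periods. The inequality always holds for large $N$. Theorem \ref{nosym} gives equilibria for which it holds with $N=1$, for arbitrary masses and pressure laws. We thus obtain smooth equilibria with nested sheared tori for an \textit{open set of perfectly conducting walls}, with no symmetry of any kind.

The frozen-in fields of \eqref{EM} are the \textit{canonical vorticities} $q_sB+m_s\operatorname{curl}u_s$, and the exact tori are theirs. We do not claim that $B$ itself is integrable, and the plasma extends to the wall. The inertia of every species is used in an essential way, so the result does not pass to the MHD limit.

The proof describes each fluid by its own diffeomorphism and by the circulation of its canonical momentum. This description belongs to the Hamiltonian theory of charged fluids; see \cite{SpKa} and, for Hall MHD, \cite{Ho} and \cite{GBRa}. We require the streamlines to be closed and let the frozen-in field lines wind freely. Closed orbits were used in \cite{Lo}, and their parametrization by an unknown embedding in \cite{GoLiTa}. That material variables can prevent a loss of derivatives goes back to \cite{EbMa}. The main new ingredient is the positivity in Lemma \ref{identity}, in which the rotational transform plays no role.

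\medskip

We first recall the form of \eqref{EM} that we need and its axisymmetric solutions.

\paragraph{Canonical momentum.} Write $\ii_B\vol=\dd A$, and let $h_s$ be the enthalpy, $h_s'(n)=p_s'(n)/n$. The canonical momentum, the canonical vorticity, and the \textit{Bernoulli function} are
\[
P_s=m_su_s^\flat+q_sA,\qquad\Omega_s=\dd P_s,\qquad b_s=\tfrac12m_s|u_s|^2+h_s(n_s)+q_s\phi .
\]
The momentum equation is then
\begin{equation}\label{Lamb}
\ii_{u_s}\Omega_s+\dd b_s=0 .
\end{equation}
Thus $b_s$ plays the role that the pressure has in MHD. On $\partial\mathcal D$ we require that $u_s$ be tangent and that $\phi=0$, and we prescribe the tangential part of $A$. The last condition fixes the normal component of $B$ and the toroidal flux. When $B$ is tangent, the wall is a perfect conductor.

\paragraph{Axisymmetric equilibria.} Let $(r,\theta,z)$ be cylindrical coordinates, let $\Sigma$ be a smoothly embedded closed disc in the half plane $r>0$, and let $M=\Sigma\times S^1$ be the corresponding solid torus of revolution. We write $y=(r,z)$, and we denote by $R$ the vector field $\partial/\partial\theta$ and by $g_0$ the Euclidean metric. Given \textit{profiles} $f_s\in C^\infty(\mathbb R)$, an \textit{axisymmetric state} is a smooth solution $(\Psi_s,n_s,\psi,\phi)$ on $\Sigma$ of
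\begin{equation}\label{GS}
\left\{
\begin{array}{l}
\Psi_s=q_s\psi+m_sr^2\lambda_s,\qquad h_s(n_s)=f_s(\Psi_s)-\tfrac12m_sr^2\lambda_s^2-q_s\phi,\\[2mm]
\displaystyle-\Delta^*\psi=r^2\sum_sq_sn_s\lambda_s,\qquad-\Delta\phi=\sum_sq_sn_s,\qquad\phi|_{\partial\Sigma}=0,
\end{array}\right.
\end{equation}
where $\lambda_s:=f_s'(\Psi_s)$ and $\Delta^*=\partial_r^2-r^{-1}\partial_r+\partial_z^2$. For every $\tau\in\mathbb R$, the fields
\[
u_s=\lambda_sR,\qquad A_\tau=\psi\,\dd\theta-\tau\log r\,\dd z
\]
then solve \eqref{EM}. The toroidal magnetic field is $\tau/r$, and
\begin{equation}\label{base}
b_s=f_s(\Psi_s),\qquad\Omega_s=\dd\Psi_s\wedge\dd\theta+\tau\omega_s,\qquad\omega_s:=\frac{q_s}r\,\dd z\wedge\dd r .
\end{equation}

\begin{definition}
An axisymmetric state is \textit{nondegenerate} if $\lambda_s$ and $1-m_sr^2f_s''(\Psi_s)$ vanish nowhere, and if the linearization of \eqref{GS} has no nonzero smooth solution with $\dot\psi=\dot\phi=0$ on $\partial\Sigma$. It is \textit{$N$-elliptic} if, on $\Sigma$ and for all $s$,
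\begin{align}
m_sr^2\lambda_s^2&<p_s'(n_s),\label{sub}\\
\big(1-m_sr^2f_s''(\Psi_s)\big)|\nabla\Psi_s|^2&<N^2m_s^2r^2\lambda_s^2.\label{ell}
\end{align}
\end{definition}

Condition \eqref{sub} says that the flow is subsonic. A nondegenerate subsonic state is $N$-elliptic for all large $N$. It is $1$-elliptic whenever $m_sr^2f_s''(\Psi_s)>1$ for all $s$.

\section{Material Formulation of the Equilibrium Problem}\label{material}

In this section we write \eqref{EM} as an equation $\mathcal F=0$, where $\mathcal F$ is a $C^1$ map between Hilbert spaces. We fix $N$ and, until the end of \S\ref{circ}, a nondegenerate $N$-elliptic state. A deformed domain $\Phi(M)$ is represented by the metric $g=\Phi^*g_0$ on $M$. The boundary data are represented by a one-form $A^b$ on $M$.

\paragraph{Function spaces.} Tensors are identified with their components in the coordinates $(r,\theta,z)$, and \textit{all of them are assumed to have period $2\pi/N$ in $\theta$}. We denote by $\langle T\rangle$ the average in $\theta$ and set $\widetilde T=T-\langle T\rangle$. The Sobolev space $H^k$ on $M$, with norm $\|\cdot\|_k$, splits accordingly as $H^k_{\rm ax}\oplus\widetilde H^k$. We use the following spaces.
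\begin{itemize}
\item $\mathcal V^k$ consists of the vector fields in $\widetilde H^k$ that are tangent to $\partial M$.
\item $\mathcal E^k=\{\xi\in\mathcal V^k\mid\pt\xi\in\mathcal V^k\}$, with norm $\|\pt\xi\|_k$. Since $\pt^{-1}$ is bounded on $\widetilde H^k$, the map $\pt:\mathcal E^k\to\mathcal V^k$ is an isomorphism.
\item $\mathcal Z^k$ consists of the closed two-forms in $\widetilde H^k$.
\item $H^k_D$ consists of the functions in $H^k$ that vanish on $\partial M$.
\item $\mathcal A^k$ consists of the one-forms $a\in H^k$ such that the tangential part of $a$ and the codifferential $\delta_0a$, taken with respect to $g_0$, vanish on $\partial M$.
\end{itemize}
The last conditions are the relative boundary conditions for the Hodge Laplacian $\Delta_H=\delta_0\dd+\dd\delta_0$. They are elliptic and self-adjoint, and the kernel is isomorphic to the cohomology group $H^1(M,\partial M)=0$; see \cite{Ta}, Chapter 5, \S9. Hence $\Delta_H:\mathcal A^{k+2}\to H^k$ is an isomorphism.

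\paragraph{The unknowns.} Choose a complete auxiliary metric on $\mathbb R^2$ for which $\partial\Sigma$ is a geodesic. For $\xi=\xi^\Sigma+\xi^\theta R\in\mathcal E^4$, put
\[
X_\xi(y,\theta)=\big(\exp_y\xi^\Sigma(y,\theta),\ \theta+\xi^\theta(y,\theta)\big).
\]
For small $\xi$ this map is $C^1$-close to the identity and preserves $\partial M$, so it is a diffeomorphism of $M$. Its derivative with respect to $\xi$ at $0$ is the identity. The unknowns are
\[
\big((\xi_s,\Gamma_s)_s,\,a,\,\phi\big)\in\prod_s(\mathcal E^4\times H^4_{\rm ax})\times\mathcal A^5\times H^5_D,
\]
and the data are $(g,A^b)\in H^5$. With $X_s=X_{\xi_s}$, they determine the fields
\begin{equation}\label{fields}
\begin{gathered}
A=A^b+a,\qquad u_s=(X_s)_*\big(f_s'(\Gamma_s)R\big),\qquad b_s=f_s(\Gamma_s)\circ X_s^{-1},\\
n_s=h_s^{-1}\big(b_s-\tfrac12m_s|u_s|_g^2-q_s\phi\big),\qquad P_s=m_su_s^\flat+q_sA .
\end{gathered}
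\end{equation}
We define $\mathcal F$ by its components
\begin{equation}\label{F}
\left\{
\begin{array}{ll}
\mathcal F_s^1=X_s^*\dd P_s-\langle X_s^*\dd P_s\rangle&\in\mathcal Z^3,\\[1mm]
\mathcal F_s^2=\pt\big(X_s^*(n_s\vol_g)\big)&\in\widetilde H^3,\\[1mm]
\mathcal F_s^3=\Gamma_s-\langle(X_s^*P_s)(R)\rangle&\in H^4_{\rm ax},\\[1mm]
\mathcal F^4=\delta_g\dd A+\dd\delta_0a-\sum_sq_sn_su_s^\flat&\in H^3,\\[1mm]
\mathcal F^5=-\Delta_g\phi-\sum_sq_sn_s&\in H^3.
\end{array}\right.
\end{equation}
The axisymmetric state gives a zero of $\mathcal F$, with $\xi_s=0$, $\Gamma_s=\Psi_s$, $a=0$, and $(g,A^b)=(g_0,A_\tau)$. We call it the \textit{base point}.

\begin{lemma}\label{C1}
Near the base point the following hold.
\begin{itemize}
\item[\bf i] $\mathcal F$ is a $C^1$ map of the unknowns and the data into the spaces shown in \eqref{F}.
\item[\bf ii] If $\mathcal F=0$, then \eqref{fields} solves \eqref{EM} on $(M,g)$, and there are functions $\sigma_s$ on $\Sigma$ such that $X_s^*\Omega_s=\dd\Gamma_s\wedge\dd\theta+\sigma_s\,\dd z\wedge\dd r$.
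\end{itemize}
\end{lemma}

\begin{proof}
\textbf{i.} We use the following result of \cite{InKaTo}. On a closed oriented three-manifold, for integers $k\ge3$ and $l\ge0$, composition $H^{k+l}\times\operatorname{Diff}^k\to H^k$ and inversion $\operatorname{Diff}^{k+l}\to\operatorname{Diff}^k$ are of class $C^l$. Here $\operatorname{Diff}^k$ is the group of $H^k$ diffeomorphisms. To apply it, regard $M$ as a subset of a three-torus, and extend $X_s-\mathrm{id}$ and all functions by a bounded linear extension operator.

Drop the index $s$. Both $X-\mathrm{id}$ and $\pt X$ are smooth $H^4$-valued functions of $\xi\in\mathcal E^4$. The compositions $g\circ X$, $A\circ X$, $\phi\circ X$ are $C^1$ with values in the algebra $H^4$. Hence so are
\[
u\circ X=f'(\Gamma)\pt X,\qquad n\circ X,\qquad V_i:=P_i\circ X .
\]
The assertion for $\mathcal F^1,\mathcal F^2,\mathcal F^3$ now follows from the formulas
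\begin{equation}\label{Cauchy}
\begin{gathered}
X^*\dd P=\dd V_i\wedge\dd X^i,\qquad(X^*P)(R)=V_i\,\pt X^i,\\
X^*(n\vol_g)=\big((n\sqrt{\det g})\circ X\big)\det DX\;\dd r\wedge\dd\theta\wedge\dd z,
\end{gathered}
\end{equation}
since $\pt DX\in H^3$. Finally, $u=(u\circ X)\circ X^{-1}$ and $n=(n\circ X)\circ X^{-1}$ are $C^1$ with values in $H^3$. This gives the assertion for $\mathcal F^4$ and $\mathcal F^5$.

\textbf{ii.} The equations $\mathcal F^1=0$ and $\mathcal F^3=0$ give
\[
X^*\Omega=\dd\langle X^*P\rangle=\dd\Gamma\wedge\dd\theta+\sigma\,\dd z\wedge\dd r .
\]
The contraction of this form with $f'(\Gamma)R$ is $-\dd(f(\Gamma))$, which is \eqref{Lamb}. Since $\Gamma$ does not depend on $\theta$,
\begin{equation}\label{mass}
X^*\big(\Div_g(nu)\vol_g\big)=f'(\Gamma)\,\mathcal F^2,
\end{equation}
so the continuity equation holds. Applying $\delta_g$ to $\mathcal F^4=0$ then shows that $\delta_0a$ is $g$-harmonic. It vanishes on $\partial M$, hence everywhere, and $\mathcal F^4=0$ is Amp\`ere's law.
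\end{proof}

\section{The Linearized Equations}

We now show that the derivative of $\mathcal F$ at the base point is invertible for all $\tau$ outside a discrete set. We treat one fluid in fixed fields first and then add Maxwell's equations. Throughout this section the metric is $g_0$ and all coefficients are evaluated at the axisymmetric state.

\paragraph{One fluid.} Drop the index $s$. For a vector field $\xi$ with zero average, put $\eta=\dd\Psi(\xi)$ and
\begin{equation}\label{vpj}
\begin{gathered}
v=[u,\xi]=\lambda\,\pt\xi-f''\eta R,\qquad
\pi=mv^\flat+\eta\,\dd\theta-\xi^\theta\dd\Psi,\qquad
j=nv-\frac{\pi(u)}{h'}\,u .
\end{gathered}
\end{equation}
Note that $\pi=mv^\flat+\ii_\xi(\dd\Psi\wedge\dd\theta)$. The operator to be studied is
\[
L_\tau:\mathcal E^k\to\mathcal Z^{k-1}\times\widetilde H^{k-1},\qquad L_\tau\xi=\big(\dd(\pi+\tau\,\ii_\xi\omega),\ \Div j\big).
\]
The definitions \eqref{vpj} contain no derivative of $\xi$ in $y$, so they make sense on each circle $\{y\}\times S^1$.

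\begin{lemma}\label{identity}
Let $w=\lambda\,\pt\xi^\Sigma$. On each circle we have
\begin{equation}\label{id}
\frac1n\langle\pi(j)\rangle=m\langle|w|^2\rangle-\frac{1-mr^2f''}{mr^2}\langle\eta^2\rangle+\Big(1-\frac{mr^2\lambda^2}{p'}\Big)\frac{\langle\pi(R)^2\rangle}{mr^2}.
\end{equation}
Consequently $\langle\pi(j)\rangle\ge c\langle|\pt\xi|^2\rangle$, with $c>0$ independent of $y$.
\end{lemma}

\begin{proof}
We have $v=w+v^\theta R$, where $v^\theta=\lambda\pt\xi^\theta-f''\eta$, and $\dd\Psi(v)=\lambda\pt\eta$. Therefore
\[
\pi(v)=m|w|^2+mr^2(v^\theta)^2+\eta v^\theta-\lambda\xi^\theta\pt\eta .
\]
Integration by parts gives $-\langle\lambda\xi^\theta\pt\eta\rangle=\langle\eta v^\theta+f''\eta^2\rangle$. Since $\pi(R)=mr^2v^\theta+\eta$, completing the square yields
\[
\langle\pi(v)\rangle=m\langle|w|^2\rangle+\frac{\langle\pi(R)^2\rangle}{mr^2}-\frac{1-mr^2f''}{mr^2}\langle\eta^2\rangle .
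\]
Together with $\pi(u)^2/h'=n\lambda^2\pi(R)^2/p'$, this proves \eqref{id}.

Wirtinger's inequality for the period $2\pi/N$ gives
\[
\langle\eta^2\rangle\le\frac{|\nabla\Psi|^2}{N^2\lambda^2}\langle|w|^2\rangle .
\]
By \eqref{sub} and \eqref{ell}, the right side of \eqref{id} is therefore at least a positive multiple of $\langle|w|^2+\pi(R)^2\rangle$. This quantity controls, in turn, the mean squares of $\pt\xi^\Sigma$, $\eta$, $v^\theta$, and $\pt\xi^\theta$.
\end{proof}

\begin{lemma}\label{onefluid}
Let $k\ge1$.
\begin{itemize}
\item[\bf i] $L_0$ is an isomorphism.
\item[\bf ii] $L_\tau=(I+\tau\mathsf T)L_0+\tau\mathsf K$, where $\mathsf T$ is bounded, $\mathsf T^2=0$, and $\mathsf K$ is compact.
\item[\bf iii] For $\xi\in\mathcal E^1$ we have $\|\pt\xi\|_1\le C_\tau(\|L_\tau\xi\|_0+\|\pt\xi\|_0)$.
\end{itemize}
\end{lemma}

\begin{proof}
\textbf{i.} Let $\mathfrak h$ be the Hilbert space of square integrable $\mathbb R^3$-valued functions of $\theta$ with period $2\pi/N$ and zero average. For each $y$, the maps $\pt\xi\mapsto\pi$ and $\pt\xi\mapsto j$ are bounded operators on $\mathfrak h$. They depend smoothly on $y$ and commute with translations in $\theta$. By Lemma \ref{identity}, the first is bounded below. It preserves the finite dimensional Fourier subspaces, so it is invertible. It follows that $\pt\xi\in\widetilde H^k$ if and only if $\pi\in\widetilde H^k$, and that
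\[
j=\mathsf S(y)\pi,\qquad\langle\pi(\mathsf S(y)\pi)\rangle\ge c'\langle|\pi|^2\rangle,
\]
where $\mathsf S$ is a smooth family of bounded operators on $\mathfrak h$ that commute with translations. If $\nu$ is the normal to $\partial M$, then $j\cdot\nu=n\lambda\,\pt(\xi\cdot\nu)$. So $\xi$ is tangent to $\partial M$ if and only if $j$ is.

Let $(\varpi,\varrho)\in\mathcal Z^{k-1}\times\widetilde H^{k-1}$. Since the second cohomology group of $M$ vanishes, $\varpi$ has a primitive $\pi_0\in H^k$; see \cite{CoMc}. After averaging over the rotations by multiples of $2\pi/N$ and subtracting $\langle\pi_0\rangle$, we may assume $\pi_0\in\widetilde H^k$. A closed one-form with zero average is exact. Hence $L_0\xi=(\varpi,\varrho)$ is equivalent to $\pi=\pi_0+\dd\chi$, where $\langle\chi\rangle=0$ and
\[
\Div\mathsf S(\pi_0+\dd\chi)=\varrho\ \text{ in }M,\qquad\nu\cdot\mathsf S(\pi_0+\dd\chi)=0\ \text{ on }\partial M .
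\]
By the Lax-Milgram theorem, this Neumann problem has a unique weak solution in $\widetilde H^1$.

The usual difference quotient argument gives $\chi\in H^{k+1}$. Indeed, one localizes and flattens the boundary in the variable $y$ only. The operator $\mathsf S$ commutes with the cutoffs and with $\pt$, and its derivatives in $y$ are bounded. Coercivity thus gives the interior and tangential estimates. The normal derivatives are then recovered from the equation, because the normal-normal entry of $\mathsf S(y)$ is coercive and so has a bounded inverse depending smoothly on $y$.

\textbf{ii} and \textbf{iii.} Write $\omega=\ii_Y\vol$ with $Y=qr^{-2}R$. Then
\[
\dd\ii_\xi\omega=(\Div\xi)\,\omega+\ii_{[\xi,Y]}\vol,
\]
and $[\xi,Y]$ involves only $\xi$ and $\pt\xi$. On the other hand, \eqref{vpj} gives
\[
\Div j=\lambda\,\pt\Big(\Div(n\xi)-\frac{\pi(u)}{h'}\Big).
\]
Combining these two formulas, we get
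\begin{equation}\label{tor}
\dd\ii_\xi\omega=\frac{\pt^{-1}\Div j}{n\lambda}\,\omega+\mathsf K_0\xi,\qquad\|\mathsf K_0\xi\|_l\le C_l\|\pt\xi\|_l\quad(l\ge0).
\end{equation}
Let $\mathbb P$ be the orthogonal projection of the two-forms in $\widetilde H^{k-1}$ onto $\mathcal Z^{k-1}$. Then \textbf{ii} holds with
\[
\mathsf T(\varpi,\varrho)=\Big(\mathbb P\Big(\frac{\pt^{-1}\varrho}{n\lambda}\,\omega\Big),0\Big),\qquad\mathsf K\xi=(\mathbb P\mathsf K_0\xi,0),
\]
and $\mathsf K$ is compact by Rellich's theorem. Formula \eqref{tor} also gives $\|L_0\xi\|_0\le C_\tau(\|L_\tau\xi\|_0+\|\pt\xi\|_0)$, so \textbf{iii} follows from \textbf{i} with $k=1$.
\end{proof}

\begin{remark}
Condition \eqref{ell} is exactly what ellipticity requires. If it fails at an interior point, there is a unit vector $e$ in the $(r,z)$-plane with $(1-mr^2f'')(\dd\Psi(e))^2=N^2m^2r^2\lambda^2$. Take $w=e\cos N\theta$ and determine $\xi^\theta$ by $\pi(R)=0$. Then \eqref{vpj} gives $\pi(e)=0$, so the principal symbol of $L_\tau$ has a kernel at the wave vector orthogonal to $e$ and $R$. This is a stationary inertial wave. We make no claim about equilibria in that regime.
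\end{remark}

\paragraph{The coupled system.} Let $\mathcal L_\tau$ be the derivative of $\mathcal F$ with respect to the unknowns at the base point.

\begin{proposition}\label{invert}
There is a closed discrete set $\mathcal T\subset\mathbb R$, with $0\notin\mathcal T$, such that $\mathcal L_\tau$ is an isomorphism for $\tau\notin\mathcal T$.
\end{proposition}

\begin{proof}
Denote a variation of the unknowns by $((\xi_s,\gamma_s)_s,a,\varphi)$. By \eqref{fields},
\[
\dot u_s=v_s+f_s''\gamma_sR,\qquad\dot b_s=\lambda_s(\gamma_s-\eta_s),\qquad h_s'\dot n_s=\dot b_s-m_su_s\cdot\dot u_s-q_s\varphi .
\]
Put $J_s=n_s\dot u_s+\dot n_su_s$. Using \eqref{mass}, we find that the five components of $\mathcal L_\tau$ are
\begin{equation}\label{lin}
\begin{gathered}
\dd(\pi_s+\tau\,\ii_{\xi_s}\omega_s+q_s\widetilde a),\qquad\lambda_s^{-1}(\Div J_s)\vol,\qquad(1-m_sr^2f_s'')\gamma_s-q_s\langle a(R)\rangle,\\
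\Delta_Ha-\sum_sq_sJ_s^\flat,\qquad-\Delta\varphi-\sum_sq_s\dot n_s .
\end{gathered}
\end{equation}
We discard the invertible factor $\lambda_s^{-1}\vol$. Consider the diagonal operator with entries
\[
(I+\tau\mathsf T_s)L_{0,s},\qquad1-m_sr^2f_s'',\qquad\Delta_H,\qquad-\Delta .
\]
It is invertible, and its inverse is affine in $\tau$. By Lemma \ref{onefluid} and Rellich's theorem, $\mathcal L_\tau$ differs from it by a compact operator that is affine in $\tau$. Here we use that $a,\varphi\in H^5$ and $J_s,\dot n_s\in H^4$. By the analytic Fredholm theorem, it suffices to show that $\mathcal L_0$ is injective. The averages and the parts with zero average decouple in \eqref{lin}, so we treat them separately.

Take an axisymmetric element of the kernel. Then $\xi_s=0$ and $J_s$ is parallel to $R$. The reflection $\theta\mapsto-\theta$ commutes with $\Delta_H$ and preserves $\mathcal A^5$. Hence the $\dd r,\dd z$ part of $a$ lies in the kernel of $\Delta_H$ and vanishes. So $a=\dot\psi\,\dd\theta$, and \eqref{lin} becomes the linearization of \eqref{GS}. The solution is smooth by elliptic regularity, and it is zero by nondegeneracy.

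Now take an element of the kernel with zero average. Then $\gamma_s=0$ and
\[
h_s'\dot n_s=-\pi_s(u_s)-q_s\varphi,\qquad J_s=j_s-\frac{q_s\varphi}{h_s'}\,u_s .
\]
The form $\pi_s+q_sa$ is closed with zero average, hence exact. The field $J_s$ is divergence free and tangent to $\partial M$. Thus $\int_M(\pi_s+q_sa)(J_s)=0$. Summing over $s$ and using the fourth equation, we obtain
\[
\sum_s\int_M\Big(\pi_s(j_s)-\frac{q_s\varphi\,\pi_s(u_s)}{h_s'}\Big)+\int_M\big(|\dd a|^2+|\delta_0a|^2\big)=0 .
\]
The fifth equation, tested with $\varphi$, gives
\[
-\sum_s\int_M\frac{q_s\varphi\,\pi_s(u_s)}{h_s'}=\int_M|\dd\varphi|^2+\sum_s\int_M\frac{q_s^2\varphi^2}{h_s'} .
\]
Therefore
\[
\sum_s\int_M\Big(\pi_s(j_s)+\frac{q_s^2\varphi^2}{h_s'}\Big)+\int_M\big(|\dd a|^2+|\delta_0a|^2+|\dd\varphi|^2\big)=0 .
\]
By Lemma \ref{identity}, this forces $\xi_s=0$, $\varphi=0$, and $\Delta_Ha=0$. Hence $a=0$ as well.
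\end{proof}

\section{Persistence of Equilibria}

The two previous sections lead to the main theorem.

\begin{theorem}\label{main}
Consider a nondegenerate $N$-elliptic axisymmetric state, and let $\tau$ lie outside the discrete set $\mathcal T$ of Proposition \ref{invert}. There are $\varepsilon_0,C>0$ with the following property. Let $\Phi:M\to\mathbb R^3$ be a smooth embedding that commutes with the rotation by $2\pi/N$, and let $A^b$ be a smooth one-form on $M$ that is invariant under this rotation. Suppose that
\[
\varepsilon:=\|\Phi-\mathrm{id}\|_{C^6}+\|A^b-A_\tau\|_{C^5}<\varepsilon_0 .
\]
Then \eqref{EM} has a solution in $\mathcal D=\Phi(M)$ for which the following hold.
\begin{itemize}
\item[\bf i] The solution is $C^\infty$ up to the wall. On the wall $u_s$ is tangent, $\phi=0$, and $\Phi^*A$ has the same tangential part as $A^b$.
\item[\bf ii] There are smooth diffeomorphisms $\Phi_s:M\to\mathcal D$ and smooth functions $\Gamma_s,\sigma_s$ on $\Sigma$ such that
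\[
\Phi_s^*u_s=f_s'(\Gamma_s)R,\qquad\Phi_s^*b_s=f_s(\Gamma_s),\qquad\Phi_s^*\Omega_s=\dd\Gamma_s\wedge\dd\theta+\sigma_s\,\dd z\wedge\dd r .
\]
\item[\bf iii] $\|\Phi_s-\mathrm{id}\|_{C^2}+\|\Gamma_s-\Psi_s\|_{C^2}+\|\sigma_s-q_s\tau/r\|_{C^1}\le C\varepsilon$. The pullbacks of $n_s,u_s,B,\phi$ by $\Phi$ differ from their axisymmetric values by at most $C\varepsilon$ in $C^1$.
\end{itemize}
For $N=1$, no symmetry is required of $\Phi$ or $A^b$.
\end{theorem}

\begin{proof}
\textit{Existence.} The data $(\Phi^*g_0,A^b)$ are within $O(\varepsilon)$ of $(g_0,A_\tau)$ in $H^5$. By Lemma \ref{C1}, Proposition \ref{invert}, and the implicit function theorem, $\mathcal F$ has a zero within $O(\varepsilon)$ of the base point. Put $\Phi_s=\Phi\circ X_s$. Lemma \ref{C1} and the embeddings $H^4\subset C^2$ and $H^3\subset C^1$ give all assertions except smoothness.

It remains to prove the following, with $\varepsilon_0$ independent of $k\ge4$: if $\xi_s\in\mathcal E^k$, $\Gamma_s\in H^k$, and $a,\phi\in H^{k+1}$, then the same holds with $k+1$ in place of $k$.

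\textit{Regularity of the potentials.} By \eqref{fields}, $n_s,u_s\in H^k$. The operator $\delta_g\dd+\dd\delta_0$ has smooth coefficients. With the boundary conditions of $\mathcal A^5$ it is an elliptic boundary problem for $g$ near $g_0$, because ellipticity is an open condition. Hence $a,\phi\in H^{k+2}$.

\textit{An estimate for the fluid variables.} Drop $s$ and set $U=(\zeta,\Gamma)$, where $\zeta=\pt\xi$. By \eqref{Cauchy}, the equations $\mathcal F^1=0$, $\mathcal F^2=0$, $\dd\mathcal F^3=0$ have the form
\begin{equation}\label{G}
\Pi\,G(W,\nabla\xi,\nabla\zeta,\nabla\Gamma)=0 .
\end{equation}
Here $G$ is a fixed smooth function, and $\Pi$ acts on each component as the identity, the average, or their difference. The vector $W\in H^k$ collects $y,\xi,\zeta,\Gamma$ and the values at $X$ of $g,A,\phi$ and their first derivatives. For $U'=(\zeta',\Gamma')$ define
\[
\mathcal PU'=\Pi\big(G_{\nabla\xi}\,\pt^{-1}\nabla\zeta'+G_{\nabla\zeta}\,\nabla\zeta'+G_{\nabla\Gamma}\,\nabla\Gamma'\big)=\sum_i\mathcal P^i(y)\,\partial_iU',
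\]
where the derivatives of $G$ are evaluated on our solution. These coefficients are of class $C^1$ on $M$, and each $\mathcal P^i(y)$ is a bounded operator from $\mathfrak h\oplus\mathbb R$ to $L^2(S^1)$.

At the base point, $\mathcal PU'$ agrees with
\[
\Big(L_\tau\pt^{-1}\zeta',\ \dd\big((1-mr^2f'')\Gamma'\big)\Big)
\]
up to an invertible factor and terms bounded by $C\|U'\|_0$. The coefficients of $\mathcal P$ converge uniformly to their base values as $\varepsilon\to0$. By Lemma \ref{onefluid}\,\textbf{iii}, we may therefore fix $\varepsilon_0$, once and for all, so that
\begin{equation}\label{apriori}
\|U'\|_1\le C\big(\|\mathcal PU'\|_0+\|U'\|_0\big),\qquad U'\in\mathcal V^1\times H^1_{\rm ax}.
\end{equation}

The arguments of $G$ lie in $H^{k-1}\cap C^1$. Apply $\partial^\alpha$, with $|\alpha|=k-1$, to \eqref{G}. The term $G_W\partial^\alpha W$ lies in $H^1$. So does every term with at least two differentiated factors, by the Gagliardo-Nirenberg inequalities. Thus $\mathcal P\partial^\alpha U\in H^1$. It follows that
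\begin{equation}\label{PQ}
\mathcal P\mathcal QU\in H^1
\end{equation}
for every differential operator $\mathcal Q$ of order $k-1$ that acts separately on $\zeta$ and $\Gamma$, has scalar principal part, and has smooth coefficients independent of $\theta$.

\textit{Tangential derivatives.} Let each of $Z_1,\dots,Z_k$ be either $R$ or a smooth vector field on $\Sigma$ tangent to $\partial\Sigma$. Their flows preserve $\mathcal V^1\times H^1_{\rm ax}$ and commute with $\Pi$ and $\pt^{-1}$. The iterated Lie derivative $U'=\pounds_{Z_2}\cdots\pounds_{Z_k}U$ lies in this space, and $\mathcal PU'\in H^1$ by \eqref{PQ}. Since the coefficients of $\mathcal P$ are Lipschitz, the images under $\mathcal P$ of the difference quotients of $U'$ along the flow of $Z_1$ are bounded in $L^2$. By \eqref{apriori}, $\pounds_{Z_1}U'\in H^1$. Hence $U\in H^{k+1}_{\rm loc}$ in the interior. Near $\partial M$, every derivative of $U$ of order $k+1$ containing at most one normal derivative is in $L^2$.

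\textit{Normal derivatives.} Use collar coordinates, with $t$ the distance to $\partial\Sigma$. Insert $U'=\chi(y)\cos(\mu t)\,U_0$ in \eqref{apriori}, where $U_0\in\mathfrak h\oplus\mathbb R$ is smooth and $\chi$ is supported in the interior of the collar. Let $\mu\to\infty$ and then shrink the support of $\chi$. This shows that $\mathcal P^t(y)$ is bounded below, uniformly in the collar.

Suppose that all derivatives of order $k+1$ with at most $l$ normal derivatives are in $L^2$, where $1\le l\le k$. Let $U'$ be a derivative of $U$ of order $k-1$ with $l-1$ normal derivatives. Then
\[
\mathcal P^t\partial_t^2U'=\partial_t(\mathcal PU')-\sum_i(\partial_t\mathcal P^i)\partial_iU'-\sum_{i\neq t}\mathcal P^i\partial_i\partial_tU' .
\]
The right side is in $L^2$, so $\partial_t^2U'\in L^2$. By induction on $l$, we get $U\in H^{k+1}$.
\end{proof}

\section{Circulation and Flux Surfaces}\label{circ}

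We next read off the geometry of these equilibria. By item \textbf{ii} of Theorem \ref{main}, the streamlines of the species $s$ are the closed curves $\Phi_s(\{y\}\times S^1)$. The equation $\mathcal F^3_s=0$ says that
\[
2\pi\,\Gamma_s(y)=\oint_{\Phi_s(\{y\}\times S^1)}\big(m_su_s^\flat+q_sA\big).
\]
Thus the deformation preserves the relation $b_s=f_s(\Gamma_s)$ between the Bernoulli function and the Kelvin circulation.

\paragraph{Rotational transform.} In the coordinates given by $\Phi_s$, the lines of canonical vorticity satisfy
\[
\dot r=-\partial_z\Gamma_s,\qquad\dot z=\partial_r\Gamma_s,\qquad\dot\theta=\sigma_s .
\]
Each regular closed level curve $\{\Gamma_s=c\}$ therefore gives an invariant torus. Its \textit{safety factor}, the reciprocal of the rotational transform, is
\begin{equation}\label{Q}
Q_s(c)=\frac1{2\pi}\oint_{\Gamma_s=c}\frac{\sigma_s}{|\nabla\Gamma_s|}\,d\ell .
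\end{equation}
We call the torus \textit{sheared} if $Q_s'(c)\ne0$.

\begin{theorem}\label{geometry}
In Theorem \ref{main}, suppose that a regular level curve $\{\Psi_s=c_1\}$ bounds a disc in the interior of $\Sigma$ in which $\Psi_s$ has exactly one critical point, and that this point is nondegenerate. Then the following hold for $\varepsilon$ small enough.
\begin{itemize}
\item[\bf i] The nearby curve $\{\Gamma_s=c_1\}$ determines a solid torus in $\mathcal D$ that is filled by one closed curve and by nested tori. These tori are regular level surfaces of $b_s$ and are invariant under $u_s$ and $\Omega_s$.
\item[\bf ii] If the axisymmetric tori are sheared for $c$ in a compact interval of regular values, then so are the deformed ones.
\item[\bf iii] If a nonzero Killing field $K$ of $\mathbb R^3$ satisfies $\dd b_s(K)=0$ and $[K,u_s]=0$ in $\mathcal D$, then $\partial\mathcal D$ is a surface of revolution.
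\end{itemize}
\end{theorem}

\begin{proof}
Drop $s$. Item \textbf{i} holds because $\Gamma$ is $C^2$-close to $\Psi$ and $f'(\Gamma)\neq0$. For \textbf{ii}, differentiating \eqref{Q} gives
\[
Q'(c)=\frac1{2\pi}\oint_{\Gamma=c}\nabla\cdot\Big(\frac{\sigma\nabla\Gamma}{|\nabla\Gamma|^2}\Big)\frac{d\ell}{|\nabla\Gamma|},
\]
with the divergence taken in the plane. This depends continuously on $(\Gamma,\sigma)\in C^2\times C^1$.

For \textbf{iii}, note that $K$ is tangent to the compact torus $\Gamma=c_1$. So it generates a rotation, and we normalize its period to be $2\pi$. As $\varepsilon\to0$, this torus converges in $C^1$ to a torus of revolution, whose only tangent Killing fields are the multiples of $R$. By compactness of the unit sphere in the space of Killing fields, $K$ is close to $\pm R$.

The field $\Phi_s^*K$ preserves $\Gamma$ and commutes with $f'(\Gamma)R$, hence with $R$. It thus projects to a vector field $\bar K$ on $\Sigma$, which is $C^1$-small by item \textbf{iii} of Theorem \ref{main}. Suppose that $\bar K$ vanishes at an interior point. Nearby orbits of $\bar K$ then stay in a small disc for time $2\pi$, and they close up at that time because the orbits of $K$ do. A nonconstant periodic orbit of a vector field with Lipschitz constant $L$ has period at least $2\pi/L$; see \cite{Yo}. So these orbits are constant.

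The zero set of $\bar K$ is therefore open and closed in the interior of $\Sigma$. It contains the nondegenerate critical point of $\Gamma$, because $\bar K$ preserves $\Gamma$. Hence $\bar K=0$, and $K$ is tangent to $\partial\mathcal D$.
\end{proof}

In the situation of \textbf{ii}, the rational tori are dense, and on all the other tori the field lines are dense. The current is smooth and $\dd b_s\neq0$ on all of them. Item \textbf{iii} shows that our solutions are not symmetric fields restricted to an asymmetric domain.

\section{Applications}

We finish by constructing states to which the theory applies. Assume that charges of both signs occur. Choose constants $\bar n_s>0$ with $\sum_sq_s\bar n_s=0$, and define the plasma frequency by $\omega_p^2=\sum_sq_s^2\bar n_s/m_s$. Given $f\in C^\infty(\mathbb R)$ and $\beta\neq0$, set
\[
f_s(x)=h_s(\bar n_s)+\frac{\beta^2q_s^2}{m_s}f\Big(\frac x{\beta q_s}\Big),\qquad\Psi_s=\beta q_s\hat\Psi_s,\qquad\psi=\beta\hat\psi .
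\]
We impose $\hat\psi=0$ on $\partial\Sigma$ and take $A^b=A_\tau$. Then $B$ is tangent to every deformed wall.

\begin{lemma}\label{slow}
Let $(\hat\Psi,\hat\psi)$ be a smooth solution of
\begin{equation}\label{limit}
\hat\Psi=\hat\psi+r^2f'(\hat\Psi),\qquad-\Delta^*\hat\psi=\omega_p^2r^2f'(\hat\Psi),\qquad\hat\psi|_{\partial\Sigma}=0 .
\end{equation}
With $f'$ and $f''$ evaluated at $\hat\Psi$, suppose that
\[
f'\ne0,\qquad r^2f''\neq1,\qquad(1-r^2f'')|\nabla\hat\Psi|^2<N^2r^2f'^2\qquad\text{on }\Sigma,
\]
and that the Dirichlet problem for
\begin{equation}\label{op}
-\Delta^*-\frac{\omega_p^2r^2f''}{1-r^2f''}
\end{equation}
has trivial kernel. Then for small $\beta\ne0$ there is a nondegenerate $N$-elliptic state. Its rescaled variables differ from $(\hat\Psi,\bar n_s,\hat\psi,0)$ by $O(\beta^2)$ in every $C^k$ norm.
\end{lemma}

\begin{proof}
We have $\lambda_s=\beta q_sf'(\hat\Psi_s)/m_s$ and $m_sf_s''=f''$. The system \eqref{GS} becomes
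\begin{gather*}
\hat\Psi_s=\hat\psi+r^2f'(\hat\Psi_s),\qquad-\Delta^*\hat\psi=r^2\sum_s\frac{q_s^2n_s}{m_s}f'(\hat\Psi_s),\qquad-\Delta\phi=\sum_sq_sn_s,\\
h_s(n_s)=h_s(\bar n_s)-q_s\phi+\frac{\beta^2q_s^2}{m_s}\Big(f(\hat\Psi_s)-\tfrac12r^2f'(\hat\Psi_s)^2\Big).
\end{gather*}
It is smooth in $\beta^2$. At $\beta=0$ it is solved by \eqref{limit} together with $\phi=0$ and $n_s=\bar n_s$. After elimination of the algebraic variables, the linearization there is triangular. Its diagonal entries are $-\Delta+\sum_sq_s^2/h_s'$ and \eqref{op}, and both are invertible. The implicit function theorem in H\"older spaces gives solutions for small $\beta$. They are smooth by elliptic regularity, and their linearizations remain invertible. Condition \eqref{sub} holds because $\lambda_s=O(\beta)$. Condition \eqref{ell}, divided by $\beta^2q_s^2$, holds by continuity.
\end{proof}

\subsection{Equilibria Without Any Symmetry}

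Convex profiles give states that are $1$-elliptic. This answers Grad's problem for \eqref{EM}.

\begin{theorem}\label{nosym}
Let the masses and pressure laws be arbitrary, and let charges of both signs occur.
\begin{itemize}
\item[\bf i] For every solid torus of revolution $M$ there is $\varepsilon_0>0$ such that every smooth domain $\mathcal D=\Phi(M)$ with $\|\Phi-\mathrm{id}\|_{C^6}<\varepsilon_0$ carries a $C^\infty$ solution of \eqref{EM} with perfectly conducting wall, nowhere vanishing current, and nonconstant Bernoulli functions.
\item[\bf ii] Let $\delta>0$, and let $\Sigma$ be the disc $(r-r_0)^2+z^2\le1$ with $r_0$ large enough. Then $\varepsilon_0$ and the solutions can be chosen so that each $\Omega_s$ has nested invariant tori around a closed curve, and the sheared ones fill a fraction at least $1-\delta$ of the volume of $\mathcal D$.
\item[\bf iii] In \textbf{ii}, no nonzero Killing field preserves the solution unless the wall is a surface of revolution.
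\end{itemize}
\end{theorem}

\begin{proof}
\textbf{i.} Choose $0<\kappa<\min_\Sigma r^2$ and put $f(x)=(x-1)^2/(2\kappa)$. Let $E$ be the solution of
\begin{equation}\label{E}
\Delta^*E=\frac{\omega_p^2r^2}{r^2-\kappa}\,E,\qquad E|_{\partial\Sigma}=1 .
\end{equation}
It exists, is unique, and is positive, by the maximum principle. Then
\[
\hat\psi=1-E,\qquad\hat\Psi=1+\frac{\kappa E}{r^2-\kappa}
\]
solve \eqref{limit}, with $f'(\hat\Psi)=E/(r^2-\kappa)>0$. Moreover $1-r^2f''=1-r^2/\kappa<0$, and \eqref{op} is the injective operator $-\Delta^*+\omega_p^2r^2/(r^2-\kappa)$. So Lemma \ref{slow} applies with $N=1$.

The function $\hat\Psi$ is not constant, because $\Delta^*(r^2-\kappa)=0$ while $\Delta^*E>0$. The axisymmetric current $\beta\sum_s(q_s^2n_s/m_s)f'(\hat\Psi_s)R$ vanishes nowhere. Fix a small $\beta\ne0$ and $\tau\notin\mathcal T$, and apply Theorem \ref{main}.

\textbf{ii} and \textbf{iii.} Take $\kappa=r_0^2/2$. Let $\rho$ be the distance to the center of $\Sigma$, and let $\mu=\sqrt2\,\omega_p$. As $r_0\to\infty$, equation \eqref{E} converges, with all derivatives of its coefficients, to $(\partial_r^2+\partial_z^2)E=\mu^2E$ on the unit disc. Hence
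\[
\hat\Psi-1\longrightarrow\frac{I_0(\mu\rho)}{I_0(\mu)}\quad\text{in every }C^k,
\]
where $I_0$ is the modified Bessel function. The limit has a single critical point, which is a nondegenerate minimum. By \eqref{Q}, the safety factor of the circle of radius $\rho$ is, in the limit and up to a constant factor,
\[
\frac{\rho}{I_1(\mu\rho)} .
\]
The function $I_1(x)/x$ is a power series in $x^2$ with positive coefficients. So this expression has nonzero derivative for $\rho>0$.

Given $\delta$, choose an annulus $\rho_0\le\rho\le\rho_1$, with $0<\rho_0<\rho_1<1$, that contains more than the fraction $1-\delta$ of the disc. Then choose, in this order, $r_0$ large, $\beta$ small, $\tau\notin\mathcal T\cup\{0\}$, and $\varepsilon_0$ small. Theorem \ref{geometry} gives both assertions.
\end{proof}

The open set of walls in this theorem contains walls whose Euclidean symmetry group is trivial. The densities $\bar n_s$ may be as large as we like, and $\tau$ sets the size of the safety factor. By neutrality, the total pressure of the underlying axisymmetric state is
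\[
\sum_sp_s(n_s)=\sum_sp_s(\bar n_s)-\frac{\beta^2\omega_p^2E^2}{2(r^2-\kappa)}+O(\beta^4).
\]
In case \textbf{ii} it is thus higher in the core than at the wall.

\subsection{Tokamaks with $N$ Field Periods}

Consider an ideal MHD tokamak with vacuum toroidal field and pressure profile $\mathsf p$, that is, a smooth solution of the Grad-Shafranov equation
\[
-\Delta^*\psi_0=r^2\mathsf p'(\psi_0),\qquad\psi_0|_{\partial\Sigma}=0 .
\]
Assume that $\mathsf p'(\psi_0)$ vanishes nowhere and that the Dirichlet problem for $-\Delta^*-r^2\mathsf p''(\psi_0)$ has trivial kernel.

\begin{theorem}
If $\omega_p$ is large enough, and $\beta\neq0$ is then small enough, there is a nondegenerate axisymmetric state with $\hat\psi$ and all $\hat\Psi_s$ as close to $\psi_0$ in $C^2$ as we wish. It is $N$-elliptic for every
\[
N>2\omega_p^2\max_\Sigma\frac{|\nabla\psi_0|}{r\,|\mathsf p'(\psi_0)|}.
\]
For each such $N$ and all $\tau$ outside a discrete set, it therefore persists under all small deformations with $N$ field periods, in the sense of Theorem \ref{main}.
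\end{theorem}

\begin{proof}
With $f=\mathsf p/\omega_p^2$, the system \eqref{limit} reads
\[
\hat\Psi=\hat\psi+\omega_p^{-2}r^2\mathsf p'(\hat\Psi),\qquad-\Delta^*\hat\psi=r^2\mathsf p'(\hat\Psi).
\]
At $\omega_p^{-2}=0$ it has the solution $\hat\Psi=\hat\psi=\psi_0$, with invertible linearization. The implicit function theorem continues this solution to small $\omega_p^{-2}$. By continuity, the operator \eqref{op} stays invertible and the pointwise conditions of Lemma \ref{slow} hold for the stated values of $N$.
\end{proof}

The lower bound on $N$ tends to infinity in the MHD limit $\omega_p\to\infty$. This is consistent with the singular currents predicted by Grad for that model.

\end{document}
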